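\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\E}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\bd}{\mathbf d}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
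\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sw}{sw}

\begin{document}
\title{Euler products and the generation of\\ linear groups by conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cC_1,\dots,\cC_k$ be arbitrary non-central conjugacy classes of a group between $\SL_n(q)$ and $\GL_n(q)$, where $n$ exceeds an absolute constant and $q$ is any prime power. We prove that some tuple in $\cC_1\times\dots\times\cC_k$ generates a group containing $\SL_n(q)$ if and only if the codimensions of the largest eigenspaces sum to at least $n$, and the tuple is not a pair of quadratic elements. When these conditions hold, we show that the proportion of generating tuples equals an explicit Euler product, with error $O(q^{-cn})$. The proportion is always at least $c(1+\log_qn)^{-2}$, and almost all absolutely irreducible tuples generate. As applications, we find the exact number of conjugates of an element needed to generate, and we show that the descent step in recognition algorithms for $\SL_n(q)$ does not require stingray elements.

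\medskip\noindent
\emph{Keywords:} random generation, conjugacy class, irreducible linear group, Euler product, stingray element.

\noindent\emph{2020 MSC:} 20P05, 20G40, 20E45, 15B52.
\end{abstract}

\section{Introduction}\label{S:intro}

Let $V:=\F_q^n$. By a \emph{class} we mean an orbit of $\SL_n(q)$, acting by conjugation, on the non-scalar elements of $\GL_n(q)$. Fix classes $\cC_1,\dots,\cC_k$ with $k\geqslant2$, and choose $x_i\in\cC_i$ independently and uniformly. Define $P$ to be the probability that $H:=\langle x_1,\dots,x_k\rangle$ contains $\SL_n(q)$. Our results depend only on the Jordan forms of the $x_i$, so they apply equally to conjugacy classes of any group between $\SL_n(q)$ and $\GL_n(q)$.

For a matrix $x$, a scalar $\lambda\in\Fb$ and an integer $j\geqslant1$, let $d(x;\lambda,j)$ be the number of Jordan blocks of $x$ with eigenvalue $\lambda$ and size at least $j$. Arrange these numbers in order as $d_1(x)\geqslant d_2(x)\geqslant\cdots$. Thus $d_1(x)$ is the largest dimension of an eigenspace. Put
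\[
\nu_i:=n-d_1(x_i),\qquad g_i:=d_1(x_i)-d_2(x_i),
\]
number the classes so that $g_1\leqslant g_2\leqslant\dots\leqslant g_k$, and put
\[
\eps:=\nu_1+\dots+\nu_k-n,\qquad \tau:=2\eps+g_1+g_2 .
\]
A matrix is \emph{quadratic} if its minimal polynomial has degree~$2$. We call the classes \emph{admissible} if $\eps\geqslant0$, and it is not the case that $k=2$ with $x_1$ and $x_2$ both quadratic. For $n>2$, inadmissible classes never generate an absolutely irreducible group.

To admissible classes we attach a number $\Pi$. If $\tau\geqslant n/10$, put $s:=\nu_2+\dots+\nu_k$ and
\begin{equation}\label{E:Pi1}
\Pi:=\prod_f\ \prod_{j=0}^{m_f-1}\bigl(1-q^{-(s-j)\deg f}\bigr)^2,
\qquad m_f:=\frac{\dim\ker f(x_1)}{\deg f},
\end{equation}
where $f$ ranges over the monic irreducible factors of the characteristic polynomial of $x_1$.

If $\tau<n/10$, then for $i=1,2$ there is a unique monic quadratic polynomial $f_i$ over $\F_q$ with $\rk f_i(x_i)<n/10$ (see Section~\ref{S:special}). Put $s:=\nu_3+\dots+\nu_k$. For roots $\alpha$ of $f_1$ and $\beta$ of $f_2$, let $\alpha',\beta'$ be the other roots, and put $\eps(\alpha,\beta):=\rk(x_1-\alpha)+\rk(x_2-\beta)+s-n$. Define
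\begin{equation}\label{E:Pi2}
\Pi:=\prod_{(\alpha,\beta)}\frac{\Phi_Q(\eps(\alpha,\beta))^2}{\Phi_Q(\tau)}\ \prod_\xi\frac{\Phi_Q(\tau)^2}{\Phi_Q(2\tau)},
\qquad \Phi_Q(e):=\prod_{j\geqslant1}(1-Q^{-e-j}).
\end{equation}
The first product is over the Galois orbits of pairs $(\alpha,\beta)$, with $Q=|\F_q(\alpha,\beta)|$. The second is over the Galois orbits of those $\xi\in\Fb$ not of the form $\alpha\beta+\alpha'\beta'$, with $Q=|\F_q(\xi)|$.

\begin{theorem}\label{T:formula}
There are absolute constants $n_0$ and $c>0$ with the following property. For all $n\geqslant n_0$, all prime powers $q$, all $k$, and all admissible classes $\cC_1,\dots,\cC_k$,
\[
P=\Pi+O(q^{-cn}),
\]
where the implied constant is absolute. The same estimate holds for the probability that $H$ is absolutely irreducible.
\end{theorem}

The main term always dominates the error term, even for $q=2$.

\begin{theorem}\label{T:bounds}
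There is an absolute constant $c>0$ such that $\Pi\geqslant c(1+\log_qn)^{-2}$ for all admissible classes. This order of magnitude is attained. If $\eps\geqslant1$, then $\Pi\geqslant\prod_{j\geqslant\eps}(1-q^{-j})^{10}$.
\end{theorem}

Together these results decide which tuples of classes can generate.

\begin{theorem}\label{T:criterion}
There are absolute constants $n_0$ and $c>0$ such that, for all $n\geqslant n_0$, all prime powers $q$ and all classes $\cC_1,\dots,\cC_k$, the following are equivalent:
\begin{enumerate}
\item[\rm(a)] some tuple in $\cC_1\times\dots\times\cC_k$ generates a group containing $\SL_n(q)$;
\item[\rm(b)] some tuple in $\cC_1\times\dots\times\cC_k$ generates an absolutely irreducible group;
\item[\rm(c)] the classes are admissible.
\end{enumerate}
When they hold, a proportion at least $1-q^{-cn}$ of the tuples in {\rm(b)} generate a group containing $\SL_n(q)$.
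\end{theorem}

The starting point for this work is the paper~\cite{GNP1} of Glasby, Niemeyer and Praeger. They found the exact proportion of irreducible pairs in two classes of stingray elements of complementary degrees. In our notation this is a case with $k=2$ and $\eps=0$. Generation by such pairs underlies the recognition algorithms in~\cite{DLLOB,HNPR}. It was estimated, for elements whose orders involve primitive prime divisors, in~\cite{PSY} for two conjugate elements and in~\cite{GNP2} in general. These arguments use the special form of the elements. Theorem~\ref{T:formula} treats all classes, including those with $\eps=0$, where reducible tuples need not be rare.

Gerhardt~\cite[Theorem 1.1]{Ger} proved that admissibility characterises the classes which topologically generate $\SL_n(K)$, for $n\geqslant3$ and $K$ an uncountable algebraically closed field; see~\cite{BGG} for other algebraic groups. This has consequences for finite groups when $n$ is fixed and $q\to\infty$. Theorem~\ref{T:criterion} shows that in large dimension Gerhardt's criterion holds over every finite field, with no further obstruction. Other results in large dimension include the theorem of Liebeck and Shalev~\cite{LS} on random elements of two fixed prime orders, and the bounds of Guralnick and Saxl~\cite{GS} for generation by conjugates. For symmetric groups, Eberhard and Garzoni~\cite{EG} found a limiting probability of generation in terms of cycle types, and Theorem~\ref{T:formula} is a linear counterpart of their result.

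We have not computed $n_0$ or $c$, and we treat only linear groups. Our results therefore do not replace the explicit bounds of~\cite{GNP1,GNP2}, the second of which covers all classical types.

Several of our tools are established ones. The quantity $E$ in Section~\ref{S:irred} is a value of the Euler form of a star-shaped quiver, as used by Crawley-Boevey~\cite{CB}. Recovering a probability from expected numbers of homomorphisms goes back to the M\"obius inversion of P.~Hall~\cite{Hall}, and has been developed by Sawin and Wood~\cite{SW}. Summing over maximal subgroups is the standard method of~\cite{LS}. That step, in Section~\ref{S:proper}, is the only one that uses the classification of finite simple groups.

In Section~\ref{S:special} we single out certain `special' modules of degree at most~$2$, and we call a tuple `clean' if none of them is a submodule or quotient of~$V$. Section~\ref{S:irred} shows that clean tuples are almost always absolutely irreducible. In Section~\ref{S:clean} we compute the proportion of clean tuples. Section~\ref{S:proper} shows that absolutely irreducible tuples almost always generate, and completes the proof of Theorem~\ref{T:formula}. Theorems~\ref{T:bounds} and~\ref{T:criterion} are proved in Section~\ref{S:bounds}, and the applications are in Section~\ref{S:comp}.

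\section{Conjugacy classes and special modules}\label{S:special}

Write $G:=\GL_n(q)$. Throughout, $n$ is sufficiently large, and $c$ is a positive absolute constant whose value may change. All $O$ and $o$ estimates are uniform in $q$ and in the classes. Until Section~\ref{S:proof1} we assume that the classes are admissible and that $k\leqslant30$.

A $G$-conjugacy class is a union of at most $n$ classes of equal size. So, when bounding a probability or an expectation from above, we may take $x_i$ uniform in its $G$-class, at the cost of a factor $n^k=q^{o(n)}$. We often use the bound $|\GL_m(Q)|\geqslant Q^{m^2}/4$.

\subsection{Classes and centralisers}

Regard $\bd(x):=(d(x;\lambda,j))$ as a vector indexed by \emph{positions} $(\lambda,j)$. Its entries sum to the size of $x$, and the number of non-zero entries is the degree of the minimal polynomial. It is additive on direct sums, and no entry increases when $x$ is restricted to an invariant subspace. By Frobenius' formula, the matrices intertwining $y$ and $x$ form a space of dimension
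\begin{equation}\label{E:frob}
\langle\bd(y),\bd(x)\rangle\leqslant\sqrt{\kappa(y)\kappa(x)},\qquad\text{where }\kappa(x):=\|\bd(x)\|^2 .
\end{equation}
For an $m\times m$ matrix $x$ put $\gamma(x):=\kappa(x)/m^2$, and note that $\gamma(x)\leqslant d_1(x)/m$.

\begin{lemma}\label{L:classes}
Let $x\in\GL_n(Q)$, for any prime power $Q$. The characteristic polynomial of $x$ has $O(n\log Q/\log n)$ distinct irreducible factors. There are $Q^{o(n)}$ similarity classes of matrices $y$ over $\F_Q$ whose characteristic polynomial divides that of $x$. The centraliser of such a matrix $y$ in its general linear group has order $Q^{\kappa(y)-o(n)}$.
\end{lemma}

\begin{proof}
There are $O(\sqrt n)$ monic irreducible polynomials of degree at most $\frac12\log_Qn$, and at most $2n/\log_Qn$ factors of larger degree. This gives the first claim. If the factors have multiplicities $a_f$, then Cauchy--Schwarz gives $\sum_f\sqrt{a_f}=O(n\sqrt{\log Q/\log n})$. Hence $\exp(O(\sum_f\sqrt{a_f}))=Q^{o(n)}$.

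The class of $y$ is given by a partition of size at most $a_f$ for each $f$, and there are $\exp(O(\sqrt{a_f}))$ such partitions. The centraliser order is $Q^{\kappa(y)}$ times one factor in $[\frac14,1]$ for each $f$ and each distinct part of its partition. There are at most $\sum_f\sqrt{2a_f}$ such factors.
\end{proof}

\subsection{Three situations}

Put $\rho_i:=n-d_1(x_i)-d_2(x_i)=2\nu_i-n+g_i$. This is non-negative, and is zero precisely when $x_i$ is quadratic. For $a\ne b$ we have
\begin{equation}\label{E:tau}
2\eps+g_a+g_b=\rho_a+\rho_b+2\sum_{i\ne a,b}\nu_i .
\end{equation}
So admissibility means that $\eps\geqslant0$ and $\tau\geqslant1$. We distinguish three situations:
\[
\text{(A) }\ \eps\geqslant n/40;\qquad
\text{(B) }\ g_i\geqslant n/40\text{ for all }i\geqslant2;\qquad
\text{(C) }\ 2\eps+g_1+g_2<n/10 .
\]
If $\tau\geqslant n/10$, then (A) or (B) holds. We fix one that does, and $s$ and $\Pi$ are as in~\eqref{E:Pi1}. Otherwise we are in situation (C), and $s$ and $\Pi$ are as in~\eqref{E:Pi2}. From now on we use only the hypothesis of the chosen situation, and not the ordering of the $g_i$.

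If $g_i>0$, the largest eigenspace of $x_i$ belongs to a unique eigenvalue $\lambda_i$, which therefore lies in $\F_q$. Moreover $x_i$ has at least $g_i$ Jordan blocks of size~$1$ with this eigenvalue. Put $\Lambda_i:=\F_q[z]/(z-\lambda_i)$ for $i\geqslant2$ in (B), and for $i\geqslant3$ in (C). In the latter case~\eqref{E:tau} gives $\nu_i<n/20$, so $g_i>0.9n$.

In (C), let $i\in\{1,2\}$. Then $\rho_i$ and $g_i$ are less than $0.1n$. So $d_2(x_i)>0.4n$, and all later entries are less than $0.1n$. The two largest entries have positions $(\alpha,1),(\alpha',1)$ or $(\alpha,1),(\alpha,2)$, and this pair of positions is Galois invariant. Accordingly $f_i$ is $(z-\alpha)(z-\alpha')$ or $(z-\alpha)^2$, and $\rk f_i(x_i)=\rho_i$. Put $\Lambda_i:=\F_q[z]/(f_i)$. As an $\F_q[x_i]$-module, $V$ has at least $d_2(x_i)-\rho_i>0.3n$ summands $\Lambda_i$.

Thus, whenever $\Lambda_i$ is defined, there is a decomposition of $\F_q[x_i]$-modules
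\begin{equation}\label{E:free}
V=\Lambda_i^m\oplus V'\qquad\text{with }m\geqslant n/40 .
\end{equation}

\subsection{Special modules}

A \emph{module} is a finite-dimensional $\F_q$-space with operators $X_1,\dots,X_k$. The tuple $(x_i)$ makes $V$ a module. A simple module $S$ has an endomorphism field, of order $Q_S$ say, and its \emph{degree} $u_S$ is its dimension over that field. We write $\Inj(A,V)$ and $\Sur(V,A)$ for the numbers of injective and surjective homomorphisms, and $\Hom_i$ for the linear maps which commute with $X_i$ alone. By~\eqref{E:frob}, $|\Hom_i(A,V)|=|\Hom_i(V,A)|$. Put
\[
\wt(A):=q^{-(k-1)n\dim A}\prod_{i=1}^k|\Hom_i(A,V)| ,
\]
which is multiplicative on direct sums. For simple $S$, define $\eps_S$ by $\wt(S)=Q_S^{-\eps_S}$.

If $\dim A\leqslant n$, then $G$ is transitive on the $N\geqslant q^{n\dim A}/4$ injective linear maps $A\to V$. A given one commutes with a random $G$-conjugate of $x_i$ with probability at most $|\Hom_i(A,V)|/N$. Hence
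\begin{equation}\label{E:first}
\E\,\Inj(A,V)\leqslant q^{o(n)}\wt(A).
\end{equation}

\begin{lemma}\label{L:dihedral}
Two operators $X_1,X_2$ over $\Fb$ which satisfy quadratic equations $f_1(X_1)=f_2(X_2)=0$ act irreducibly only in dimension $1$ or $2$. The irreducible pairs in dimension~$2$ are classified by $\xi=\tr(X_1X_2)$, which takes every value not of the form $\alpha\beta+\alpha'\beta'$.
\end{lemma}

\begin{proof}
If $v$ is an eigenvector of $X_1+X_2$, then $\langle v,X_1v\rangle=\langle v,X_2v\rangle$ is invariant. In dimension~$2$, a basis made of one eigenvector of each operator puts an irreducible pair in the form
$X_1=\left(\begin{smallmatrix}\alpha&1\\0&\alpha'\end{smallmatrix}\right)$,
$X_2=\left(\begin{smallmatrix}\beta&0\\r&\beta'\end{smallmatrix}\right)$.
Here $\xi=\alpha\beta+\alpha'\beta'+r$. Such a pair is reducible precisely when $r=0$ or $r=-(\alpha-\alpha')(\beta-\beta')$.
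\end{proof}

\begin{definition}
In situation (A), no module is special. In (B), the \emph{special} modules are the simple modules $\F_q[z]/(f)$, with $f$ as in~\eqref{E:Pi1}, on which $X_1=z$ and $X_i=\lambda_i$ for $i\geqslant2$. In (C), they are the simple modules on which $f_1(X_1)=f_2(X_2)=0$ and $X_i=\lambda_i$ for $i\geqslant3$. A tuple is \emph{clean} if $V$ has no special submodule and no special quotient.
\end{definition}

Special modules have degree at most~$2$, so absolutely irreducible tuples are clean. In (B) they have degree~$1$, and $\eps_S=s-m_f\geqslant\eps$. In (C), Lemma~\ref{L:dihedral} shows that they correspond to the factors of~\eqref{E:Pi2}, with $Q_S=Q$. Those of degree~$1$ have $\eps_S=\eps(\alpha,\beta)\geqslant\eps$. Those of degree~$2$ have $\eps_S=\rho_1+\rho_2+2s=\tau\geqslant1$, and at most $Q$ of them have $Q_S=Q$.

\section{Clean tuples and absolute irreducibility}\label{S:irred}

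Let $U$ be a simple module of degree $u\leqslant n/2$, with endomorphism field $K=\F_Q\subset\Fb$. Let $\bu_i$ be the vector $\bd(X_i)$, where $X_i$ is viewed as a $u\times u$ matrix over $K$. Then $|\Hom_i(U,V)|=Q^{\langle\bu_i,\bd(x_i)\rangle}$. If $U$ embeds in $V$ for some tuple, then it embeds $K$-linearly in $V\otimes K$, so
\begin{equation}\label{E:dom}
\bw_i:=\bd(x_i)-\bu_i\quad\text{has non-negative entries for all $i$.}
\end{equation}
Put $w:=n-u$ and $E:=(k-1)uw-\sum_i\langle\bu_i,\bw_i\rangle$.

\begin{lemma}\label{L:E}
If $U$ satisfies~\eqref{E:dom} and is not special, then $E\geqslant n/40$.
\end{lemma}

\begin{proof}
Suppose first that $u=1$, so each $X_i$ is a scalar $\mu_i\in K$. Then
\[
E=1+\eps+\sum_i\bigl(d_1(x_i)-d(x_i;\mu_i,1)\bigr).
\]
This settles (A). In (B) some $i\geqslant2$ has $\mu_i\ne\lambda_i$, and it contributes at least $g_i$. In (C) some $i$ contributes at least $0.3n$.

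Now let $u\geqslant2$. Let $h_i$ be the largest entry of $\bu_i$, and call the positions where it occurs the \emph{peaks} of $i$. Let $r_i$ be the number of peaks, and let $y_i$ be the sum of the entries of $\bw_i$ away from the peaks. We have
\begin{equation}\label{E:Esplit}
E=w\Bigl(\sum_i(u-h_i)-u\Bigr)+\sum_i\sum_{p}\bw_i(p)\bigl(h_i-\bu_i(p)\bigr),
\end{equation}
where $p$ ranges over all positions. The $X_i$ have no common eigenvector over $\Fb$, so $\sum_i(u-h_i)\geqslant u$. If this inequality is strict, then $E\geqslant w\geqslant n/2$. So assume that $\sum_i(u-h_i)=u$.

Suppose that two indices $a,b$ have more than one peak. Each contributes at least $u/2$ to $\sum_i(u-h_i)$. Hence $X_a$ and $X_b$ are quadratic and the other $X_i$ are scalar, so $u=2$ by Lemma~\ref{L:dihedral}. Then~\eqref{E:Esplit} and~\eqref{E:tau} give
\[
E=y_a+y_b+2\sum_{i\ne a,b}y_i\geqslant\rho_a+\rho_b+2\sum_{i\ne a,b}\nu_i=2\eps+g_a+g_b .
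\]
This suffices in (A) and (B), and also in (C) if $\{a,b\}\ne\{1,2\}$. In the remaining case, since $U$ is not special, the peaks of some $i$ miss an entry of $\bd(x_i)$ exceeding $0.4n$. Then $E\geqslant y_i>0.4n$.

Finally, suppose that $r_i=1$ for all $i$ other than some index $b$, and put $r:=r_b$. For $i\ne b$ we have $u-h_i\leqslant h_b\leqslant u/r$. So at any position $p$ other than the peak of $i$,
\[
h_i-\bu_i(p)\geqslant\max\{1,\,u-2u/r\}\geqslant r/3,
\]
using $u\geqslant r$. Hence $3E\geqslant y_b+r\sum_{i\ne b}y_i$. On the other hand, the entries of $\bd(x_i)$ at the peaks show that
\[
\nu_i\leqslant(u-h_i)+y_i\quad(i\ne b),\qquad \nu_b\leqslant(u-h_b)+w-\frac{w-y_b}{r}.
\]
Adding these and using $\sum_i\nu_i\geqslant n$ gives $y_b+r\sum_{i\ne b}y_i\geqslant w$. Therefore $E\geqslant w/3\geqslant n/6$.
\end{proof}

\begin{proposition}\label{P:irred}
The probability that the tuple is clean but not absolutely irreducible is $O(q^{-cn})$.
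\end{proposition}

\begin{proof}
If $V$ is not absolutely irreducible, it has a simple submodule or a simple quotient of degree at most $n/2$. (This may be $V$ itself.) By transposition, it suffices to bound the probability of a non-special simple submodule $U$ of degree $u\leqslant n/2$.

Fix $u$ and $Q$, and fix the similarity classes over $\F_Q$ of the operators $X_i$ on $U$. By~\eqref{E:dom} and Lemma~\ref{L:classes}, there are $Q^{o(n)}$ choices for these classes. The sum of $1/|\Aut U|$ over the modules with these data is at most the product of the class sizes divided by $|\GL_u(Q)|$. By Lemma~\ref{L:classes} this is at most $Q^{(k-1)u^2-\sum_i\|\bu_i\|^2+o(n)}$.

The number of submodules isomorphic to $U$ is $\Inj(U,V)/|\Aut U|$, and
\[
\wt(U)=Q^{\sum_i\langle\bu_i,\bd(x_i)\rangle-(k-1)un}.
\]
So by~\eqref{E:first} the expected number of submodules with these data is at most $Q^{-E+o(n)}$. Now apply Lemma~\ref{L:E}, and sum over the at most $n^2$ pairs $(u,Q)$.
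\end{proof}

\section{The proportion of clean tuples}\label{S:clean}

Special submodules and special quotients are not independent in situation (C). We therefore compute their joint moments. Put $D:=\lfloor n/160\rfloor$, and fix a non-trivial additive character $\psi$ of $\F_q$. Recall that the average of $\psi$ over the values of a bilinear form of rank $r$ is $q^{-r}$.

\begin{lemma}\label{L:bilinear}
Let $X,Y$ be $\F_q$-spaces of dimension at most $D$, and let $(v,v')\mapsto v\cdot v'$ be a bilinear map on $X\times Y$ whose values span a space $\cZ$. Let $m\geqslant4D$, and choose $v_1,\dots,v_m\in X$ and $v'_1,\dots,v'_m\in Y$ independently and uniformly. For each $\varphi\in\cZ$, the event $\sum_jv_j\cdot v_j'=\varphi$ has probability $(1+O(q^{-D}))/|\cZ|$. The same holds if we also require that the $v_j$ span $X$ and the $v_j'$ span $Y$.
\end{lemma}

\begin{proof}
Distinct functionals on $\cZ$ give distinct bilinear forms on $X\times Y$. At most $q^{2Dr}$ forms have rank $r$, and each gives a Fourier coefficient $q^{-mr}$. So Fourier inversion gives the first claim, with relative error $O(q^{2D-m})$.

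There are at most $q^D$ hyperplanes $X_0$ in $X$, and each contains all the $v_j$ with probability $q^{-m}$. Given this event, the first claim applies to the span of $X_0\cdot Y$, which has index at most $q^D$ in $\cZ$. So these events contribute $O(q^{2D-m})/|\cZ|$ in total. The same argument applies to $Y$.
\end{proof}

In (C), let $\sigma_i$ be the sum of the roots of $f_i$. For a module $A$, let $\overline A$ be obtained by replacing $X_i$ by $\sigma_i-X_i$ for $i=1,2$. Then $S\mapsto\overline S$ is an involution on the special modules which preserves $Q_S$ and $u_S$. If $u_S=1$, let $\zeta_S$ be the sum of the $g_i$ over those $i\in\{1,2\}$ for which $f_i$ is a square. If $u_S=2$, let $\zeta_S:=0$. When $f_i$ has distinct roots $\alpha,\alpha'$, we have $\rk(x_i-\alpha)+\rk(x_i-\alpha')=2\nu_i+g_i$. It follows that
\begin{equation}\label{E:zeta}
\eps_S+\eps_{\overline S}+\zeta_S=u_S\tau .
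\end{equation}
In formulas concerning a single module $S$, we write $Q=Q_S$ and $[a]_r:=\prod_{j=0}^{r-1}(Q^a-Q^j)$.

\begin{lemma}\label{L:moments}
Let $A=\bigoplus S^{a_S}$ and $B=\bigoplus S^{b_S}$ be direct sums of special modules, each of dimension at most $D$. Then
\[
\E\bigl[\Inj(A,V)\Sur(V,B)\bigr]=(1+O(q^{-D}))\,M(A,B),
\]
where
\begin{align*}
M(A,B)&:=\prod_{S=\F_q[z]/(f)}[m_f]_{a_S}[m_f]_{b_S}\,Q^{-s(a_S+b_S)}&&\text{in {\rm(B)}},\\
M(A,B)&:=\prod_S Q^{-\eps_Sa_S-\eps_{\overline S}b_{\overline S}}\sum_{r\geqslant0}Q^{-\zeta_Sr}\frac{[a_S]_r[b_{\overline S}]_r}{|\GL_r(Q)|}&&\text{in {\rm(C)}}.
\end{align*}
\end{lemma}

\begin{proof}
Put $a:=\dim A$ and $b:=\dim B$. For a linear map $\varphi\colon A\to B$, let $N(\varphi)$ be the number of pairs of linear maps $\iota\colon A\to V$ and $\pi\colon V\to B$ with $\iota$ injective, $\pi$ surjective and $\pi\iota=\varphi$. Let $N_i(\varphi)$ be the number of these pairs in which both maps commute with $X_i$. Since $a+b<n$, the group $\SL_n(q)$ is transitive on the $N(\varphi)$ pairs. Hence
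\begin{equation}\label{E:exact}
\E\bigl[\Inj(A,V)\Sur(V,B)\bigr]=\sum_\varphi N(\varphi)^{1-k}\prod_{i=1}^kN_i(\varphi).
\end{equation}

Suppose that $\Lambda_i$ is defined. Then $A$ and $B$ are $\Lambda_i$-modules, and the spaces $\Hom_i(A,\Lambda_i)$ and $\Hom_i(\Lambda_i,B)$ have dimensions $a$ and $b$. Let $\cZ_i$ be the span of the composites $A\to\Lambda_i\to B$. Decompose $\iota$ and $\pi$ according to~\eqref{E:free}, and let $\iota',\pi'$ be the components involving $V'$. If the other components of $\iota$ span $\Hom_i(A,\Lambda_i)$, then $\iota$ is injective, and dually for $\pi$. Applying Lemma~\ref{L:bilinear} for each choice of $(\iota',\pi')$ gives
\[
N_i(\varphi)=(1+O(q^{-D}))\,|\Hom_i(A,V)|\,|\Hom_i(V,B)|\,p_i(\varphi).
\]
Here $p_i$ is the distribution of the sum of $\pi'\iota'$, for uniform $\iota'$ and $\pi'$, and an independent uniform element of $\cZ_i$. If $\Lambda_i$ is one-dimensional, then $\cZ_i$ contains all linear maps and $p_i(\varphi)=q^{-ab}$. In the same way, $N(\varphi)=(1+O(q^{-D}))q^{n(a+b)-ab}$.

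In (B) we conclude that $N_i(\varphi)/N(\varphi)=(1+O(q^{-D}))q^{-\nu_i(a+b)}$ for all $i\geqslant2$. Also $\sum_\varphi N_1(\varphi)=\prod_S[m_f]_{a_S}[m_f]_{b_S}$. The first formula follows from~\eqref{E:exact}.

In (C), the right side of~\eqref{E:exact} is $1+O(q^{-D})$ times
\[
\wt(A)\wt(B)\,q^{ab}\sum_\varphi p_1(\varphi)p_2(\varphi).
\]
The characters of the space of maps $\varphi$ are $\varphi\mapsto\psi(\tr T\varphi)$, for linear maps $T\colon B\to A$. The Fourier coefficient of $p_i$ at $T$ vanishes unless $T\perp\cZ_i$. In that case it equals $q^{-r_i(T)}$, where $r_i(T)$ is the rank of the form $(\iota,\pi)\mapsto\tr(T\pi\iota)$ on $\Hom_i(A,V)\times\Hom_i(V,B)$.

For $i=1,2$, the elements of $\Hom_i(A,\Lambda_i)$ are the maps $v\mapsto\ell(v)z+\ell((X_i-\sigma_i)v)$, for linear functionals $\ell$ on $A$. So $\cZ_i$ consists of the maps $X_i\varphi-\varphi(\sigma_i-X_i)$ with $\varphi$ linear. Therefore $T$ is orthogonal to both $\cZ_1$ and $\cZ_2$ precisely when it is a module homomorphism $B\to\overline A$. By Parseval's identity,
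\[
q^{ab}\sum_\varphi p_1(\varphi)p_2(\varphi)=\sum_{T\in\Hom(B,\overline A)}q^{-r_1(T)-r_2(T)} .
\]

Such a $T$ is given by one $a_S\times b_{\overline S}$ matrix over $\F_{Q_S}$ for each $S$. The number of these matrices of rank $r$ is $[a_S]_r[b_{\overline S}]_r/|\GL_r(Q)|$. The ranks $r_i(T)$ are invariant under automorphisms of $A$ and $B$, and are additive on direct sums. So it remains to find them when $A=S$, $B=\overline S$ and $T$ is the identity map.

If $u_S=2$, or if $f_i$ has distinct roots, then $S$ is a projective $\Lambda_i$-module. Every $\pi\iota$ then lies in $\cZ_i$, so $r_i(T)=0$. Otherwise $f_i=(z-\alpha)^2$ and $X_i=\alpha$ on $S$. Then $r_i(T)$ is $\dim S$ times the rank of the natural map $\ker(x_i-\alpha)\to V/\im(x_i-\alpha)$, and that rank is $g_i$. In all cases $q^{-r_1(T)-r_2(T)}=Q^{-\zeta_S}$, as required.
\end{proof}

\begin{proposition}\label{P:clean}
The probability that the tuple is clean is $\Pi+O(q^{-cn})$.
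\end{proposition}

\begin{proof}
In (A) every tuple is clean. The product~\eqref{E:Pi1} has at most $n$ squared factors, each with $s-j>\eps\geqslant n/40$. So $\Pi=1-O(q^{-cn})$. Assume now that (B) or (C) holds. Below, $A$ and $B$ range over direct sums of special modules.

\emph{Inclusion and exclusion.} Put $\theta_Q(a):=(-1)^aQ^{a(a-1)/2}/|\GL_a(Q)|$ and $\theta(A):=\prod_S\theta_{Q_S}(a_S)$. Let $J$ be the indicator of the event that $V$ has no special submodule. Let $A_0$ be the sum of all special submodules of $V$. If $S$ has multiplicity $e$ in $A_0$, the $q$-binomial theorem gives $\sum_a\theta_Q(a)[e]_a=\prod_{j<e}(1-Q^j)$, which is zero unless $e=0$. Hence
\[
J=\sum_A\theta(A)\Inj(A,V).
\]
The absolute values of the terms add up to $\Sigma(A_0)$, where
\[
\Sigma(A):=\prod_S\prod_{j<a_S}(1+Q^j)\leqslant\prod_{S:\,a_S>0}5\,Q^{a_S(a_S-1)/2}.
\]

\emph{Truncation.} Let $J_D$ be the part of the sum for $J$ with $\dim A\leqslant D$. Then $J=J_D$ if $\dim A_0\leqslant D$, and $|J-J_D|\leqslant\Sigma(A_0)$ in any case. The probability that $A_0\cong A$ is at most $\E\,\Inj(A,V)/|\Aut A|$. So~\eqref{E:first} gives
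\begin{align*}
\E(J-J_D)^2&\leqslant q^{o(n)}\sum_{\dim A>D}\ \prod_{S:\,a_S>0}100\,Q^{-(\eps_S+1)a_S}\\
&\leqslant q^{-D/8+o(n)}\prod_S\Bigl(1+100\sum_{a\geqslant1}Q^{-(\eps_S+1-u_S/8)a}\Bigr).
\end{align*}
The modules of degree~$1$ contribute bounded factors, whose product is $q^{o(n)}$ by Lemma~\ref{L:classes}. Those of degree~$2$ contribute $1+O(Q^{-7/4})$ each, so their product is bounded. Thus $\E(J-J_D)^2=O(q^{-cn})$.

Define $J'$ and $J'_D$ in the same way using quotients. By Cauchy--Schwarz, the probability $\E[JJ']$ that the tuple is clean equals $\E[J_DJ'_D]+O(q^{-cn})$. By Lemma~\ref{L:moments},
\[
\E[J_DJ_D']=\sum_{\dim A,\,\dim B\leqslant D}(1+O(q^{-D}))\,\theta(A)\theta(B)M(A,B).
\]

The unrestricted sum $\sum_{A,B}\theta(A)\theta(B)M(A,B)$ is a product over $S$ of double series, indexed by multiplicities $(a,b)$. In (B) the $(a,b)$ term is $O(Q^{-a-b})$. In (C) the inner sum in $M(A,B)$ is at most $Q^{ab}$, so the absolute value of the $(a,b)$ term is at most
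\[
16\,Q^{-(a-b)^2/2-(\eps_S+1/2)a-(\eps_{\overline S}+1/2)b}.
\]
Arguing as above, with factors $1+O(Q^{-5/4})$ in degree~$2$, we obtain
\[
\sum_{A,B}q^{(\dim A+\dim B)/8}\,|\theta(A)\theta(B)|\,M(A,B)\leqslant q^{o(n)}.
\]
So we may remove both the factors $1+O(q^{-D})$ and the restriction on dimensions, with total error $O(q^{-cn})$.

\emph{Evaluation.} In (B), the $q$-binomial theorem gives
\[
\sum_a\theta_Q(a)[m_f]_aQ^{-sa}=\prod_{j<m_f}(1-Q^{j-s}),
\]
and we obtain~\eqref{E:Pi1}. In (C) we use Euler's identities
\[
\sum_{a\geqslant0}\theta_Q(a)Q^{-ea}=\Phi_Q(e),\qquad
\sum_{r\geqslant0}\frac{Q^{r(r-1)-er}}{|\GL_r(Q)|}=\frac1{\Phi_Q(e)},
\]
together with $\theta_Q(a)[a]_r=(-1)^rQ^{r(r-1)/2}\theta_Q(a-r)$. Summing first over $a$ and $b$, and using~\eqref{E:zeta}, the factor at $S$ becomes
\[
\Phi_Q(\eps_S)\Phi_Q(\eps_{\overline S})\sum_{r\geqslant0}\frac{Q^{r(r-1)-(\eps_S+\eps_{\overline S}+\zeta_S)r}}{|\GL_r(Q)|}
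=\frac{\Phi_Q(\eps_S)\Phi_Q(\eps_{\overline S})}{\Phi_Q(u_S\tau)} .
\]
The product over all special $S$ is~\eqref{E:Pi2}.
\end{proof}

\section{Absolutely irreducible tuples which do not generate}\label{S:proper}

The aim of this section is to prove the following result and to deduce Theorem~\ref{T:formula}.

\begin{proposition}\label{P:proper}
The probability that $H$ is absolutely irreducible but does not contain $\SL_n(q)$ is $O(q^{-cn})$.
\end{proposition}

Let $Z$ be the group of scalars. The group $\Gamma:=HZ\,\SL_n(q)$ depends only on the classes. If $H$ does not contain $\SL_n(q)$, then $HZ$ lies in a maximal subgroup of $\Gamma$ which does not contain $\SL_n(q)$. By~\cite[Theorem 1.2]{GLT}, the group $\Gamma/Z$ has $O(n^6+n\log\log q)=q^{o(n)}$ conjugacy classes of maximal subgroups. By Aschbacher's theorem~\cite{Asch}, \cite[Theorem 1.2.1]{KL}, an irreducible maximal subgroup of this kind lies in a $G$-conjugate of one of the following groups $M$:
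\begin{enumerate}
\item[(a)] the similarity group of a non-degenerate alternating form, or symmetric form with $q$ odd;
\item[(b)] $\GL_m(q)\wr S_t$, where $n=mt$ and $t\geqslant2$;
\item[(c)] $\GL_m(q^t).t$, where $n=mt$ and $t$ is prime;
\item[(d)] $Z\,\GL_n(q_0)$ for a proper subfield $\F_{q_0}$, or $Z\,\GU_n(q_0)$ with $q=q_0^2$;
\item[(e)] $\GL_a(q)\otimes\GL_b(q)$, where $n=ab$ and $2\leqslant a\leqslant b$;
\item[(f)] $(\GL_m(q)\otimes\dots\otimes\GL_m(q)).S_t$ with $n=m^t$ and $t\geqslant2$, or the normaliser of a group of symplectic type;
\item[(g)] a group with $M/Z$ almost simple, whose perfect residual is absolutely irreducible, is not $\SL_n(q)$, cannot be written over a proper subfield, and preserves no non-degenerate bilinear or Hermitian form.
\end{enumerate}
So it suffices to show, for each such $M$, that with probability $O(q^{-cn})$ the group $H$ is absolutely irreducible and lies in a conjugate of $M$.

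\subsection{Invariant forms}

For case (a) we use Scott's inequality~\cite[Theorem 1]{Scott}. If a group is generated by operators $X_1,\dots,X_k$ on a space $\cW$, and $X_0=X_1\cdots X_k$, it states that
\[
\sum_{i=0}^k\rk(X_i-1)\geqslant2\dim\cW-e-e^*,
\]
where $e$ and $e^*$ are the dimensions of the invariants of the group in $\cW$ and $\cW^*$. The point of the next proof is that a single bad tuple forces bad tuples to be rare.

\begin{lemma}\label{L:forms}
The probability that $H$ is absolutely irreducible and lies in a group of type {\rm(a)} is at most $q^{-n/2+o(n)}$.
\end{lemma}

\begin{proof}
Let $\cW$ be the space of all alternating forms, or of all symmetric forms with $q$ odd. Fix multipliers $\mu_1,\dots,\mu_k\in\F_q^*$, in at most $q^k$ ways. Let $X_i$ be $\mu_i^{-1}$ times the operator induced by $x_i$ on $\cW$. Each $G$-orbit of non-degenerate forms makes up a proportion of $\cW$ that is bounded below. So a given non-degenerate form is fixed by $X_i$ with probability $O(q^{-\rk(X_i-1)})$. The expected number of non-degenerate forms fixed by all the $X_i$ is therefore $O(q^{-h})$, where
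\[
h:=\sum_{i=1}^k\rk(X_i-1)-\dim\cW
\]
depends only on the classes and the multipliers.

We may assume that some absolutely irreducible tuple in these classes fixes a non-degenerate form in this sense. Apply Scott's inequality to that tuple. The spaces $\cW$ and $\cW^*$ embed in $V^*\otimes V^*$ and $V\otimes V$, so $e,e^*\leqslant1$ by Schur's lemma. Hence $h\geqslant\dim\ker(X_0-1)-2$.

Over $\Fb$, the operator $X_0$ is induced by an isometry of the form. An isometry with distinct eigenvalues preserves an orthogonal decomposition into subspaces of dimension at most~$2$. It therefore fixes at least $n/2$ independent elements of $\cW\otimes\Fb$. Such isometries are Zariski dense in the isometry group, so by semicontinuity the same bound holds for every isometry. Thus $h\geqslant n/2-2$.
\end{proof}

\subsection{The remaining subgroups}

Put
\[
\delta:=(k-1)n^2-\sum_i\kappa(x_i)=n\eps+\sum_i\sum_jd_j(x_i)\bigl(d_1(x_i)-d_j(x_i)\bigr).
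\]
In (A) we have $\sum_i\nu_i\leqslant41\eps$. In general, the term for $i$ is at least $\nu_ig_i$. In (C) it is at least $0.3n\rho_i$ for $i=1,2$. Hence
\begin{equation}\label{E:delta}
\delta\geqslant\frac{n}{41}\,s\quad\text{in (A) and (B)},\qquad
\delta\geqslant\frac n{41}(\rho_1+\rho_2+s)\quad\text{in (C)}.
\end{equation}
In particular $\delta\geqslant n/41$. By Lemma~\ref{L:classes}, the probability that $H$ lies in a conjugate of $M$ is at most
\begin{equation}\label{E:union}
n^k\,|G:M|\prod_i\frac{|x_i^G\cap M|}{|x_i^G|}\leqslant q^{-\delta+o(n)}R(M),
\qquad R(M):=\frac1{|M|}\prod_i|x_i^G\cap M| .
\end{equation}
Put $\eta:=10^{-5}$, and let $t_0$ be a sufficiently large absolute constant. We first treat imprimitive groups with many blocks.

\begin{lemma}\label{L:wreath}
Let $M=\GL_m(q)\wr S_t$, and let $f\in\F_q[z]$ be monic of degree $j\in\{1,2\}$. The number of $y\in M$ with $\rk f(y)\leqslant r$ is at most $|M|^{1-1/j}(q^mt)^{O(r)}e^{O(\sqrt t)}$. Consequently, if $t>t_0$, then $R(M)\leqslant q^{\delta/2+o(n)}$.
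\end{lemma}

\begin{proof}
Consider a cycle of $y$ on the $t$ blocks, of length $\ell$. Let $A\in\GL_m(q)$ be the product of the $\ell$ matrices along it, and let $r'$ be the rank of $f(y)$ on the span of its blocks. We count the choices for the $\ell$ matrices.
\begin{itemize}
\item Let $\ell>j$. Each eigenspace of $y$ on this span has dimension at most $m$, so $r'\geqslant(\ell-j)m\geqslant\ell m/3$. There are at most $q^{\ell m^2}\leqslant q^{3mr'}$ choices.
\item Let $\ell=j$. Then $A+f(0)$ is a diagonal block of $f(y)$, so it has rank at most $r'$. There are at most $|\GL_m(q)|^{\ell-1}q^{2mr'}$ choices.
\item Let $\ell=1$ and $j=2$. Then $A$ is determined by $\ker f(A)$, its action on this kernel, and the images of $r'$ further vectors. In dimension $v$, the solutions of $f(X)=0$ form classes of sizes $O(q^{2e(v-e)})$, with at most one for each $e\leqslant v$. So there are $O(q^{v^2/2})$ solutions. This leaves at most $C|\GL_m(q)|^{1/2}q^{2mr'}$ choices, for an absolute constant $C$.
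\end{itemize}
The cycles of length greater than $j$ cover at most $3r$ blocks. So these cycles, and the ranks $r'$ of all the cycles, can be chosen in $t^{O(r)}$ ways. If $j=1$, the other blocks are fixed. If $j=2$, they are permuted by some $\pi$ with $\pi^2=1$. The sum of $C^{\mathrm{fix}(\pi)}$ over all such $\pi$ is at most $\sqrt{t!}\,e^{O(\sqrt t)}$, as one sees by evaluating the exponential generating function $\exp(Cz+z^2/2)$ at $z=\sqrt t$. This proves the first claim.

Now let $t>t_0$, so that $(q^mt)^{O(r)}\leqslant q^{\eta nr}$. We have $|x_i^G\cap M|\leqslant q^{\eta n\nu_i+o(n)}$ for every $i$. Indeed, for $\nu_i<n/2$ this is the case $j=1$, and otherwise it follows from $|M|\leqslant(q^mt)^n$. In (A) and (B) use this bound for $i\geqslant2$, and use $|x_1^G\cap M|\leqslant|M|$. In (C) use it for $i\geqslant3$, and use $|x_i^G\cap M|\leqslant|M|^{1/2}q^{\eta n\rho_i+o(n)}$ for $i=1,2$. In each situation~\eqref{E:delta} gives $R(M)\leqslant q^{41\eta\delta+o(n)}$.
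\end{proof}

For the other groups we prove a single inequality. It needs the following bound for tensor squares, in which $\sw$ interchanges the two tensor factors.

\begin{lemma}\label{L:square}
Let $A,B\in\GL_m(\Fb)$. Every eigenspace of $A\otimes B$ has dimension at most $\sqrt{\kappa(A)\kappa(B)}$. Every eigenspace of $\Lambda^2A$, of $S^2A$, or of $(A\otimes1)\sw$ has dimension at most $\kappa(A)/2+m$.
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{E:frob}. For the second, decompose the space into Jordan blocks $W_i$ for $A$. Each of the three operators is then a direct sum of pieces indexed by the pairs $i\leqslant j$.

In each piece, the dimension of the $\lambda$-eigenspace is at most that of the $\lambda'$-eigenspace of $A\otimes A$ on $W_i\otimes W_j$. Here $\lambda'=\lambda$ for the first two operators, whose pieces are submodules or quotients of $W_i\otimes W_j$. For the third operator $\lambda'=\lambda^2$: its square is $A\otimes A$, and an eigenvector in the piece is determined by its component in $W_i\otimes W_j$. The pieces with $i=j$ contribute at most $\sum_i\dim W_i=m$. Those with $i<j$ contribute at most half the dimension of an eigenspace of $A\otimes A$.
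\end{proof}

\begin{lemma}\label{L:star}
Let $M$ be as in {\rm(b)} with $t\leqslant t_0$, or as in {\rm(c)--(g)}. Then for all $x\in G$,
\begin{equation}\label{E:star}
|x^G\cap M|\leqslant q^{\eta n}|M|^{1-\gamma(x)} .
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma=\gamma(x)$, and let $y\in x^G\cap M$. The claim is trivial if $|M|\leqslant q^{\eta n}$. It also follows if the number of $M$-classes of such $y$, multiplied by the maximum of $|M|^\gamma/|C_M(y)|$, is at most $q^{\eta n}$.

\emph{Case} (b). The $M$-class of $y$ is determined by its cycle lengths $\ell$ and the classes of its cycle products $A$. The characteristic polynomial of $A$ divides that of $x^\ell$, so there are $q^{o(n)}$ classes by Lemma~\ref{L:classes}. By Frobenius reciprocity, the restriction of $y$ to the span of a cycle has $\kappa=\ell\kappa(A)$. The triangle and Cauchy--Schwarz inequalities for the vectors $\bd$ now give
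\[
\kappa(x)\leqslant\Bigl(\sum\sqrt{\ell\kappa(A)}\Bigr)^2\leqslant t\sum\kappa(A).
\]
As $C_M(y)$ contains the product of the centralisers of the matrices $A$, its order is at least $q^{\kappa(x)/t-o(n)}\geqslant|M|^\gamma q^{-o(n)}$.

\emph{Case} (c). Here $|M|^\gamma\leqslant tq^{\kappa(x)/t}$. Put $K=\F_{q^t}$. Suppose first that $y$ is $K$-linear, with $m\times m$ matrix $A$. Over $\Fb$, $y$ is the direct sum of the $t$ Galois conjugates of $A$, so $\kappa(x)\leqslant t^2\kappa(A)$. If $t\leqslant t_0$, apply Lemma~\ref{L:classes} over $K$. It gives $q^{o(n)}$ classes, with centralisers of order at least $q^{t\kappa(A)-o(n)}$. If $t>t_0$, note that $x$ determines the at most $m$ elementary divisors of $A$, each up to Galois conjugacy. So there are at most $t^m$ classes, with centralisers of order at least $4^{-m}q^{t\kappa(A)}$, and $(4t)^m\leqslant q^{\eta n/2}$.

Next let $y$ lie in a given non-trivial coset of $\GL_m(K)$. By Shintani descent~\cite{Shi}, $y^t$ is conjugate in $\GL_m(K)$ to some $A\in\GL_m(q)$. The class of $A$ determines that of $y$, and the centraliser of $y$ in $\GL_m(K)$ is isomorphic to that of $A$ in $\GL_m(q)$. Over $\Fb$, $y$ permutes $t$ blocks cyclically with cycle product $A$. So $x^t$ determines the class of $A$, and $\kappa(x)=t\kappa(A)$. Lemma~\ref{L:classes} completes this case.

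\emph{Case} (d). In both cases $|M|\geqslant q_0^{n^2}/4$. For each scalar $\lambda$, the elements of $\GL_n(q_0)$ similar to $\lambda x$ form at most one class, of size at most $q_0^{n^2-\kappa(x)+o(n)}$. This settles the subfield case.

In the unitary case, $|x^G\cap M|/|x^G|$ is the proportion of non-degenerate Hermitian forms that $x$ multiplies by a scalar. There are at least $q_0^{n^2}/4$ non-degenerate forms. For each multiplier that occurs, the relevant forms lie in an $\F_{q_0}$-space of dimension at most $\kappa(x)$. Hence $|x^G\cap M|\leqslant q_0^{n^2-\kappa(x)+o(n)}$.

\emph{Case} (e). Let $y=A\otimes B$. Over $\Fb$, $y$ has a filtration whose $a$ quotients are scalar multiples of $B$. So $\kappa(x)\leqslant a^2\kappa(B)$ by~\eqref{E:frob}. Thus $\gamma(B)\geqslant\gamma$, and similarly $\gamma(A)\geqslant\gamma$. Each pair of classes for $(A,B)$ therefore contributes at most $|M|^{1-\gamma}q^{o(n)}$ elements.

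There are at most $q^{a+b}\leqslant q^{2n/a}$ pairs of classes, which suffices if $a>t_0$. If $a\leqslant t_0$, fix the class of $A$ and an eigenvalue $\lambda$ of $A$. The characteristic polynomial of $\lambda B$ divides that of $x$. Lemma~\ref{L:classes} over $\F_q(\lambda)$ then leaves $q^{o(n)}$ classes for $B$.

\emph{Reduction of cases} (f) \emph{and} (g). Assume that $|M|>q^{\eta n}$. A symplectic-type normaliser has order at most $qn^{O(\log n)}$. A tensor-induced group with $t\geqslant3$ has order $q^{O(n^{2/3}\log n)}$. So in (f) only the tensor-induced group with $t=2$ remains.

In (g), let $L$ be the socle of $M/Z$. Sporadic groups are too small. If $L$ is of Lie type in a characteristic not dividing $q$, then $\log|\Aut L|=O(\log^2n)$ by~\cite{LaS}, which is also too small. If $L=A_r$, then $V$ is not the fully deleted permutation module, which is self-dual. Hence $n\geqslant cr^2$ by~\cite{James,Wag}, and again $|M|=q^{o(n)}$.

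So $L$ is of Lie type in the defining characteristic, of rank $l$ over $\F_{q_1}$ say. By Steinberg's theorem, $V\otimes\Fb$ is a tensor product of distinct Frobenius twists of $r$ non-trivial restricted modules. The set of twists is invariant under the $q$th power map, so $q_1\leqslant q^r$ (see~\cite[Section 5.4]{KL}). Each factor has dimension greater than $l$, and $|M|\leqslant q^{O(rl^2)}$. It follows that $r\leqslant2$ and $n=O(l^2)$. In particular, $L$ is classical of large rank.

We now use~\cite[Theorem 5.1]{Lub}, which lists the restricted irreducible modules of dimension at most $l^3/8$ for $l>11$. Those which are not self-dual occur only in type $A_l$. They are the natural module $W$, the modules $\Lambda^2W$ and $S^2W$, and their duals. The group $L$ is not unitary, since then $V^*$ would be a Galois twist of $V$ and there would be an invariant form. So $L=\PSL_m(q_1)$, with $q_1\leqslant q^2$ and $n\asymp m^2$. Moreover $V\otimes\Fb$ is $\Lambda^2W'$, $S^2W'$ or $W'\otimes W''$, where $W'$ and $W''$ are twists of $W$ or $W^*$.

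\emph{The surviving groups.} Each remaining $M$ has a subgroup $M_0$ of index at most~$2$, whose elements are scalar multiples of matrices $\Lambda^2A$, $S^2A$ or $A\otimes B$. In (f), $A$ and $B$ are arbitrary in $\GL_m(q)$. In (g), $M_0$ consists of the elements inducing inner-diagonal automorphisms, and $A,B$ are twists of one element of $\GL_m(q_1)$ or of its inverse transpose. The elements outside $M_0$ have the form $(A_1\otimes A_2)\sw$ over $\Fb$.

The groups $\GL_m(q)$, $\GL_m(q_1)$ and $M$ all have $q^{O(m)}=q^{o(n)}$ conjugacy classes. So, for any $\gamma_0$, the number of elements of $M_0$ whose factors all satisfy $\gamma(\,\cdot\,)\geqslant\gamma_0$ is at most $|M|^{1-\gamma_0}q^{o(n)}$.

If $y\in M_0$, its factors satisfy $\gamma(\,\cdot\,)\geqslant\gamma-O(1/m)$. This follows from case (e) for $A\otimes B$, and from Lemma~\ref{L:square} and $\gamma\leqslant d_1(x)/n$ otherwise. So there are at most $|M|^{1-\gamma}q^{o(n)}$ such $y$.

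If $y=(A_1\otimes A_2)\sw$, then $y$ is similar to $(A_1A_2\otimes1)\sw$. Lemma~\ref{L:square} gives $\gamma(A_1A_2)\geqslant2\gamma-2/m$. So $y^2=A_1A_2\otimes A_2A_1$ lies in a fixed subset of $M$ of size at most $|M|^{1-2\gamma}q^{o(n)}$. By the Frobenius--Schur formula, the sum over $M$ of the square of the number of square roots is at most $|M|$ times the class number of $M$. Cauchy--Schwarz now shows that there are at most $|M|^{1-\gamma}q^{o(n)}$ such $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:proper}]
Lemma~\ref{L:forms} deals with (a). Lemma~\ref{L:wreath} and~\eqref{E:union} deal with (b) when $t>t_0$. Every other $M$ has order at most $q^{3n^2/4}$ and satisfies~\eqref{E:star}. Since $\sum_i(1-\gamma(x_i))=1+\delta/n^2$, we obtain
\[
R(M)\leqslant q^{k\eta n}|M|^{\delta/n^2}\leqslant q^{30\eta n+3\delta/4}.
\]
As $\delta\geqslant n/41$, the probability~\eqref{E:union} is at most $q^{-n/200}$.
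\end{proof}

\subsection{Proof of Theorem~\ref{T:formula}: an arbitrary number of classes}\label{S:proof1}

For $k\leqslant30$ the theorem follows from Propositions~\ref{P:irred}, \ref{P:clean} and~\ref{P:proper}. Now let $k$ be arbitrary.

If $\sum_i\nu_i>3n$, discard classes until the sum lies in $(2n,3n]$. Both the old and the new tuple are in situation (A), so both have $\Pi=1-O(q^{-cn})$. Discarding cannot increase the probability of generation. So we may assume that $\sum_i\nu_i\leqslant3n$.

Divide the indices $i\geqslant3$ with $\nu_i\leqslant n/8$ into batches. Do this so that each batch has $\sum\nu_i\leqslant n/4$, and all but at most one have $\sum\nu_i>n/8$. Replace the elements $x_i$ of each batch by their product $y$, and put $\lambda:=\prod\lambda_i$. The new tuple has at most $30$ entries and generates a subgroup of $H$.

For invertible $x$ and $x'$, we have $\rk(x'x-1)=\rk(x'-1)+\rk(x-1)$ whenever the images of $x-1$ and $x'-1$ meet trivially and their kernels span $V$. Apply this repeatedly to the elements $\lambda_i^{-1}x_i$ of a batch. At each step the hypothesis fails with probability $O(q^{-3n/4})$. So, with probability $1-O(nq^{-3n/4})$, every batch satisfies $\rk(y-\lambda)=\sum\nu_i$. By comparing dimensions, it then also satisfies
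\begin{equation}\label{E:merge}
\ker(y-\lambda)=\bigcap\ker(x_i-\lambda_i),\qquad \im(y-\lambda)=\sum\im(x_i-\lambda_i).
\end{equation}

The rank condition depends only on the classes of the products $y$. Condition on these classes, assuming that it holds. The entries of the new tuple are then independent and uniform in their classes. Each $y$ has $d_1(y)=n-\sum\nu_i$ and $d_1(y)-d_2(y)\geqslant n/2$. So the new tuple is admissible and is in the same situation as the old one, with the same $\eps$, $s$ and $\Pi$. By~\eqref{E:merge}, it is clean precisely when the old tuple is clean.

The case $k\leqslant30$ now shows that $P\geqslant\Pi-O(q^{-cn})$, and that the old tuple is clean with probability $\Pi+O(q^{-cn})$. Generating tuples are absolutely irreducible, and absolutely irreducible tuples are clean. Both assertions follow.\qed

\section{Lower bounds for the Euler product}\label{S:bounds}

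\begin{proof}[Proof of Theorem~\ref{T:bounds}]
Write $Q_f=q^{\deg f}$. The zeta function of the affine line gives
\begin{equation}\label{E:line}
\prod_f\Phi_{Q_f}(e)=\Phi_q(e-1)\qquad(e\geqslant1),
\end{equation}
where $f$ ranges over all monic irreducible polynomials. Also $\Phi_q(0)>1/4$.

For~\eqref{E:Pi2}, the denominators are at most~$1$, and there are at most four orbits of pairs $(\alpha,\beta)$. Hence $\Pi\geqslant\Phi_q(\eps)^8\Phi_q(\tau-1)^2$. Since $\tau\geqslant\max\{1,2\eps\}$, both lower bounds follow.

For~\eqref{E:Pi1}, the inequality $s-m_f\geqslant\eps$ gives $\Pi\geqslant\prod_f\Phi_{Q_f}(\eps)^2$, the product being over the factors of the characteristic polynomial of $x_1$. If $\eps\geqslant1$, this is at least $\Phi_q(\eps-1)^2$ by~\eqref{E:line}. If $\eps=0$, it is at least $\Phi_q(0)^2\prod_f(1-1/Q_f)^2$. The product of $1-1/Q_f$ over all irreducible polynomials of degree at most $e$ has order of magnitude $1/e$. Take $e=\lceil\log_qn\rceil$. The at most $n$ factors of larger degree contribute at least $(1-1/n)^n$. This proves the first bound.

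To see that it is attained, let $k=2$ and let $x_2$ be a transvection. Let $x_1$ be a cyclic matrix whose characteristic polynomial is divisible by every monic irreducible $f\ne z$ of degree at most $\log_q(n/2)$. Then $s=m_f=1$, and $\Pi=\prod_f(1-1/Q_f)^2=O((1+\log_qn)^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:criterion}]
Clearly (a) implies (b). If $\eps<0$, the largest eigenspaces of the $x_i$ have non-zero intersection over $\Fb$. If $k=2$ and both elements are quadratic, Lemma~\ref{L:dihedral} applies. So (b) implies (c).

If (c) holds, Theorems~\ref{T:formula} and~\ref{T:bounds} give $P\geqslant c(1+\log_qn)^{-2}>0$ for large $n$, which proves (a). The probabilities of generation and of absolute irreducibility differ by $O(q^{-cn})$. Dividing by this lower bound for $P$ gives the last assertion.
\end{proof}

\section{Consequences for generation and computation}\label{S:comp}

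\subsection*{Generation by conjugates}

Guralnick and Saxl~\cite{GS} showed that, for $n\geqslant5$, any non-scalar $x\in\GL_n(q)$ has $n$ conjugates which generate a group containing $\SL_n(q)$. In large dimension we obtain the exact number for each element.

\begin{corollary}
Let $n\geqslant n_0$, let $x\in\GL_n(q)$ be non-scalar, and put $\nu:=n-d_1(x)$. The least number of $\SL_n(q)$-conjugates of $x$ which generate a group containing $\SL_n(q)$ is $\lceil n/\nu\rceil$, unless $x$ is quadratic with $\nu=n/2$. In that case it is~$3$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T:criterion} with all classes equal, noting that a quadratic element has $\nu\leqslant n/2$.
\end{proof}

\subsection*{Descent without stingray elements}

Put $\omega(e):=\prod_{j=1}^e(1-q^{-j})$. An $e$-stingray element $x$ is one that acts irreducibly and non-trivially on the $e$-dimensional space $\im(x-1)$. For two stingray classes of degrees $e_1\geqslant e_2$ with $e_1+e_2=n$, formula~\eqref{E:Pi1} reads
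\[
\Pi=\omega(e_2)^2(1-q^{-e_1e_2})^2 .
\]
By~\cite[Lemma 7.3]{GNP1}, the proportion of irreducible pairs is $P(e_1,e_2)\,\omega(e_1)\omega(e_2)/\omega(n)$, where $P(e_1,e_2)$ is the proportion computed in that paper. So $P(e_1,e_2)=\omega(e_2)+O(q^{-cn})$. The leading terms $1-q^{-1}-q^{-2}$ found there are thus the beginning of the Euler factor for the trivial module.

The algorithms in~\cite{DLLOB,HNPR} use stingray pairs to pass from $\SL_N(q)$ to a naturally embedded $\SL_n(q)$, that is, one acting on an $n$-dimensional subspace and fixing a complement pointwise. Our last result shows that, for $n\geqslant n_0$, this step needs neither irreducible action on $\im(x-1)$ nor any condition on element orders beyond semisimplicity.

\begin{corollary}
Let $y_1,y_2\in\GL_N(q)$ be semisimple, with $e_i:=\rk(y_i-1)\geqslant1$. Suppose that $n:=e_1+e_2$ satisfies $n_0\leqslant n\leqslant N$. Let $x_i\in\GL_n(q)$ be the direct sum of the restriction of $y_i$ to $\im(y_i-1)$ and an identity matrix. Suppose that the classes of $x_1,x_2$ are admissible. Then independent random $\GL_N(q)$-conjugates of $y_1$ and $y_2$ generate a group containing a naturally embedded $\SL_n(q)$ with probability at least $P/4\geqslant c(1+\log_qn)^{-2}$.
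\end{corollary}

\begin{proof}
Choose a decomposition $\F_q^N=U\oplus F$ with $\dim U=n$. Choose conjugates of $x_1,x_2$ in $\GL(U)$ which generate a group containing $\SL(U)$, and extend them by the identity on $F$. This gives a pair of conjugates of $y_1,y_2$. The pair determines $U$ and $F$, so no pair arises twice.

Write $G_m=\GL_m(q)$. The centralisers of $y_i$ and $x_i$ are $T_i\times G_{N-e_i}$ and $T_i\times G_{n-e_i}$, for the same group $T_i$. So the proportion of pairs obtained is $P$ times
\[
\frac{|G_n|\,|G_{N-e_1}|\,|G_{N-e_2}|}{|G_N|\,|G_{N-n}|\,|G_{e_1}|\,|G_{e_2}|}
=\frac{\omega(n)\,\omega(N-e_1)\,\omega(N-e_2)}{\omega(N)\,\omega(N-n)\,\omega(e_1)\,\omega(e_2)}
\geqslant\Phi_q(1)^2>\frac14 .\qedhere
\]
\end{proof}

\end{document}
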